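\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\z}{{\boldsymbol z}}
\newcommand{\f}{{\boldsymbol f}}
\newcommand{\X}{{\boldsymbol X}}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\GL}{\mathrm{GL}}

\title[Lifting without admissibility]{Mahler's method in several variables:\\ Lifting algebraic relations without admissibility}
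\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The lifting theorem of Adamczewski and Faverjon describes the algebraic relations between the values at an algebraic point $\ba$ of the solutions of a linear $T$-Mahler system. It requires the pair $(T,\ba)$ to be admissible. We prove a lifting theorem for every matrix $T$ with non-negative integer entries and every regular algebraic point $\ba$ whose orbit tends to the origin. The matrix may be singular or have roots of unity as eigenvalues, the coordinates may tend to zero at different rates, and no independence condition is imposed on $\ba$.

The relations lift to an explicit torus coset through $\ba$, which depends only on $(T,\ba)$. This coset is the whole torus in the admissible case, but it can have smaller dimension than the Zariski closure of the orbit. In the same generality, we obtain a purity theorem and a Liouville-type inequality. In particular, none of the values considered is a $U$-number.
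\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An algebraic relation over $\Q(\z)$ between analytic functions produces relations between their values at algebraic points. A lifting theorem says that, for some class of functions, all relations between values arise in this way. For linear Mahler systems in several variables, the first such theorem is due to Adamczewski and Faverjon \cite{AF18}. The restriction it places on the system has since been removed. The restriction it places on the transformation and the point, called admissibility, goes back in some form to Mahler \cite{Ma30}. The purpose of this paper is to remove it.

\subsection{Mahler's transformations and linear Mahler systems}

Let $T=(t_{i,j})$ be an $n\times n$ matrix with non-negative integer entries, and let $\z=(z_1,\ldots,z_n)$. We write $T\z$ for the point with coordinates $\prod_j z_j^{t_{i,j}}$. Thus $(T\z)^\mu=\z^{\mu T}$ for a row vector $\mu\in\Z^n$. Let $\Q\{\z\}$ be the ring of convergent power series with coefficients in $\Q\subset\C$. We consider column vectors $\f=(f_1,\ldots,f_m)\in\Q\{\z\}^m$ satisfying a \emph{$T$-Mahler system}
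\begin{equation}\label{eq:mahler}
\f(T\z)=A(\z)\f(\z),\qquad A\in\GL_m(\Q(\z)).
\end{equation}

\begin{defi}
A point $\ba\in(\Q^\star)^n$ is \emph{attracted} if $T^k\ba\to\boldsymbol 0$. It is \emph{regular} if $A$ is defined and invertible at $T^k\ba$ for all $k\geq0$.
\end{defi}

Put $A_k(\z)=A(T^{k-1}\z)\cdots A(\z)$. Near an attracted regular point, the formula $\f(\z)=A_k(\z)^{-1}\f(T^k\z)$, with $k$ large, defines $\f$ as a holomorphic function.

\subsection{Previous results}

By \cite[Theorem 3.4]{AF18}, which rests on Masser's vanishing theorem \cite{Mas82}, the pair $(T,\ba)$ is \emph{admissible} if and only if $\ba$ is attracted and the following conditions hold.
\begin{enumerate}
\item[(a)] No eigenvalue of $T$ is zero or a root of unity.
\item[(b)] The spectral radius of $T$ has an eigenvector with positive coordinates.
\item[(c)] There is no $\mu\neq0$ such that $(T^k\ba)^\mu=1$ for all $k$ in an arithmetic progression.
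\end{enumerate}

\subsubsection{The case $n=1$}
Here these conditions hold at every attracted point. Ku.~Nishioka \cite{Ni90} proved that the functions and their values have the same transcendence degree. The lifting theorem is due to Philippon \cite{Ph15} and to Adamczewski and Faverjon \cite{AF17}. The latter authors recently proved a Liouville-type inequality \cite{AFLiou} and a linear disjointness theorem for values at several points \cite{AFdis}.

\subsubsection{The case $n\geq2$}
For admissible pairs, lifting and purity theorems were proved in \cite{AF18} for regular singular systems, and in \cite{AF26} for all systems. The lifted relation in \cite{AF26} has algebraic functions as coefficients. Brechler \cite{Br26} showed that polynomial coefficients suffice. Nishioka, Tanaka and Tanuma \cite{NTT} simplified the vanishing theorem and the proof for a single transformation. The lifting theorems of \cite{AF18,AF26,Br26} all assume (a), (b) and (c).

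\subsubsection{What goes wrong without admissibility}\label{sec:example}
Let $\mathfrak f(z)=\sum_k z^{2^k}$. The functions $\mathfrak f(z_1)$ and $\mathfrak f(z_2)$ are algebraically independent, but take the same value at $\ba=(1/2,1/2)$. Together with $1$, they satisfy a Mahler system for $T=\mathrm{diag}(2,2)$. The relation between the values lifts to the diagonal, which is the Zariski closure of the orbit.

One might therefore expect relations to lift to the orbit closure in general. This is false. The same functions satisfy a Mahler system for $T=\mathrm{diag}(2,4)$, and for this matrix the orbit of $\ba$ is Zariski dense. A general theorem has to take into account multiplicative relations between \emph{different} iterates, here between $T^k\ba$ and $T^{2k}\ba$.

\section{Main results}

Suppose that $T$ has an attracted point. By Lemma \ref{lem:growth}, the sum of the entries in the $i$-th row of $T^k$ is $\asymp k^{d_i}\rho_i^k$, with $d_i\in\N$ and $\rho_i>1$. We call $k^{d_i}\rho_i^k$ the \emph{type} of $z_i$, and $\rho_i$ its \emph{growth rate}. Two types are \emph{commensurable} if $d_i=d_j$ and $\log\rho_i/\log\rho_j\in\mathbb Q$. Let $\A=\A(T)$ be the subgroup of $\mathbb Q_{>0}^\star$ generated by the ratios $\log\rho_i/\log\rho_j$ attached to commensurable types.

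We say that a property holds for \emph{sufficiently divisible} $k$ if it holds for all positive multiples of some positive integer.

\begin{defi}
A \emph{resonance} of $(T,\ba)$ is a finitely supported family $(\mu_a)_{a\in\A}$ in $\Z^n$ such that $\prod_a(T^{ak}\ba)^{\mu_a}$ is independent of $k$, for sufficiently divisible $k$. Let $H(T,\ba)$ be the largest subtorus of $\mathbb G_m^n$ on which, for every resonance,
\[
\prod_a(T^{ak}\z)^{\mu_a}=1\qquad\text{for sufficiently divisible }k.
\]
We set $\V(T,\ba)=\ba\cdot H(T,\ba)$.
\end{defi}

\begin{thm}[Lifting]\label{thm:lift}
Let $T$ be any square matrix with non-negative integer entries, let $\f\in\Q\{\z\}^m$ satisfy \eqref{eq:mahler}, and let $\ba\in(\Q^\star)^n$ be attracted and regular. Let $P\in\Q[X_1,\ldots,X_m]$ be a homogeneous polynomial with $P(\f(\ba))=0$. Then there is $Q\in\Q[\z,\X]$, homogeneous in $\X$, such that
\[
Q(\ba,\X)=P(\X)\qquad\text{and}\qquad Q(\z,\f(\z))=0\ \text{ for all $\z\in\V(T,\ba)$ near $\ba$.}
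\]
\end{thm}

Conversely, a relation on $\V(T,\ba)$ specializes at $\ba$, so the theorem describes all homogeneous relations. Inhomogeneous ones are covered by adding the function $1$ to the system.

\begin{coro}\label{cor:trdeg}
Under the same assumptions, with $\V=\V(T,\ba)$,
\[
\mathrm{tr.deg}_{\Q}\big(f_1(\ba),\ldots,f_m(\ba)\big)=\mathrm{tr.deg}_{\Q(\V)}\big(f_1|_\V,\ldots,f_m|_\V\big).
\]
\end{coro}

In the main cases, the coset is easy to locate.

\begin{prop}\label{prop:coset}
Let $\ba$ be attracted.
\begin{enumerate}
\item[(i)] If no eigenvalue of $T$ is a root of unity, then $H(T,\ba)$ contains the identity component of the Zariski closure of $\ba^{\Z}$.
\item[(ii)] If $\A(T)=\{1\}$, then $T^k\V(T,\ba)$ is the Zariski closure of $\{T^{kl}\ba:l\geq1\}$, for sufficiently divisible $k$.
\item[(iii)] If $(T,\ba)$ is admissible, then $\V(T,\ba)=\mathbb G_m^n$.
\end{enumerate}
\end{prop}

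By (iii), Theorem \ref{thm:lift} recovers the known lifting theorems. Case (ii) includes all irreducible matrices, whatever their spectrum. Under the hypothesis of (i), the relations at a point $(\gamma,\ldots,\gamma)$ lift to relations between the one-variable series $f_i(z,\ldots,z)$. In both examples of Section \ref{sec:example}, the coset is the diagonal.

Our second result removes admissibility from the purity theorem for independent transformations of \cite{AF18,AF26}.

\begin{thm}[Purity]\label{thm:purity}
For $1\leq i\leq r$, let $\f_i$ satisfy a $T_i$-Mahler system, and let $\ba_i$ be an attracted regular point for this system. Assume that the growth rates of any two variables belonging to different systems are multiplicatively independent. Then the multiplication map
\[
\Q[\f_1(\ba_1)]\otimes_{\Q}\cdots\otimes_{\Q}\Q[\f_r(\ba_r)]\longrightarrow\C
\]
is injective. Equivalently, the ideal of algebraic relations between all these values is generated by the relations within each $\f_i(\ba_i)$.
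\end{thm}

Our third result is quantitative. It is a counterpart in several variables of the inequality of \cite{AFLiou}.

\begin{thm}[Liouville-type inequality]\label{thm:liouville}
Keep the assumptions of Theorem \ref{thm:lift} on $T$, $\f$ and $\ba$. For every number field $K$ and every $\delta\geq1$, there is $C>0$ such that each $P\in K[\X]$ of degree at most $\delta$ satisfies
\[
P(\f(\ba))=0\qquad\text{or}\qquad|P(\f(\ba))|\geq e^{-C(1+h(P))}.
\]
In particular, the field $\Q(\f(\ba))$ contains no $U$-number.
\end{thm}

\begin{rem}
Regularity cannot be dropped from Theorem \ref{thm:lift}, since $\prod_k(1-2z^{2^k})$ vanishes at $1/2$. We do not treat singular points here. Our proof of Theorem \ref{thm:liouville} gives no control of $C$ in terms of $\delta$, so it does not decide whether the transcendental values are $S$-numbers.
\end{rem}

Section \ref{sec:orbits} puts the orbit in a normal form, and Section \ref{sec:vanishing} contains the vanishing results. In Sections \ref{sec:families} and \ref{sec:proof}, we state and prove a transcendence theorem for families of \emph{pure} systems, in which only one speed of convergence matters. In Section \ref{sec:reduction}, we factor an arbitrary solution into pure ones. The factors are then iterated at different speeds, and a deformation argument is needed to return from the factors to $\f$. The main results are deduced in Section \ref{sec:final}.

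\subsubsection*{Notation}
The absolute logarithmic Weil height is denoted by $h$. For a vector, a matrix or a polynomial, $h$ is the affine height of the tuple of coefficients. Tori are connected. Tori and rational maps are defined over $\Q$. The valuation of a vector is the least valuation of its coordinates.

\section{Orbits of attracted points}\label{sec:orbits}

\subsection{Growth of the coordinates}

Let $w_i(k)$ be the sum of the entries in the $i$-th row of $T^k$.

\begin{lem}\label{lem:growth}
Let $\ba$ be attracted. Then $w_i(k)\asymp k^{d_i}\rho_i^k$ for some $d_i\in\N$ and $\rho_i>1$, and $w_j=O(w_i)$ whenever $t_{i,j}>0$. After replacing $T$ by a sufficiently divisible power, $-\log|(T^k\ba)_i|/(k^{d_i}\rho_i^k)$ has a finite positive limit.
\end{lem}

\begin{proof}
No row of $T$ is zero, so $w_i(k)\leq w_i(k+1)\ll w_i(k)$. Also $w_i(k+1)\geq t_{i,j}w_j(k)$. Since some iterate of $\ba$ lies in the open unit polydisc, $-\log|(T^k\ba)_i|\asymp w_i(k)$ for large $k$.

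We may pass to a power of $T$ whose irreducible diagonal blocks are primitive or zero. Let $\rho_i$ be the spectral radius of the submatrix on the indices accessible from $i$. Then $w_i(k)\gg\rho_i^k$. By the Perron--Frobenius theorem, $\rho_i$ is the only eigenvalue of this submatrix of modulus $\rho_i$. Hence $w_i(k)$ and $-\log|(T^k\ba)_i|$ both have the form $p(k)\rho_i^k+o(\rho_i^k)$, with non-zero polynomials $p$ of the same degree.

Finally, some block accessible from $i$ gives access to no other block. It is primitive, and it is not $(1)$ because $\ba$ is attracted. Thus $\rho_i>1$.
\end{proof}

\subsection{Affine orbits}

Fix two finitely generated torsion-free subgroups $\Gamma$ and $\Omega$ of $\Q^\star$. For a torus $Y$, we write its character group $M$ additively, and denote by $x^\mu$ the function attached to $\mu\in M$. We write $\Q[M]$ for the ring of Laurent polynomials, and $E=\Q(M)$ for its field of fractions.

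\begin{defi}
An \emph{affine orbit} is a torus $Y$ with a map $\sigma(y)=y_1\cdot Ty$, where $T$ is an isogeny of $Y$ with eigenvalues in $\Omega$, such that the points $y_k=\sigma^k(1)$ satisfy two conditions: all numbers $x^\mu(y_k)$ lie in $\Gamma$, and no non-trivial character equals $1$ at every $y_k$.

It has \emph{type} $\theta(k)=k^d\rho^k$, where $\rho>1$, if $h(x^\mu(y_k))=O(\theta(k))$ for all $\mu$, and if the limits
\[
\omega(\mu)=\lim_{k\to\infty}-\log|x^\mu(y_k)|/\theta(k)
\]
exist and are not all zero.
\end{defi}

We let $\sigma$ act on functions by composition, so that $\sigma x^\mu=x^\mu(y_1)x^{\mu T}$. For $\mu\neq0$, the sequence $x^\mu(y_k)$, viewed in the lattice $\Gamma$, is a non-constant exponential polynomial with frequencies in $\Omega$. Since $\Omega$ is torsion-free, the Skolem--Mahler--Lech theorem gives:
\begin{equation}\label{eq:SML}
\text{for $\mu\neq0$, the sequence $x^\mu(y_k)$ takes each value finitely often.}
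\end{equation}
For an orbit of type $\theta$, we extend $\omega$ to a valuation on $E$ by $\omega(\sum a_\mu x^\mu)=\min\{\omega(\mu):a_\mu\neq0\}$. It satisfies $\omega\circ\sigma=\rho\,\omega$.

Let $(Y_j,\sigma_j)$ be finitely many affine orbits, and let $b_j$ be positive integers. The \emph{join} of the $(Y_j,\sigma_j^{b_j})$ is the Zariski closure $Z\subset\prod Y_j$ of the group generated by the points $(y_{j,b_jk})_j$, $k\geq0$. It is a torus because $\Gamma$ is torsion-free, and it is an affine orbit for $\prod\sigma_j^{b_j}$. By \eqref{eq:SML}, $Z$ does not change when all $b_j$ are multiplied by the same integer, and $Z$ projects onto each $Y_j$.

\subsection{Normalization}

\begin{lem}\label{lem:normal}
Let $\ba_0$ be attracted for $T_0$, and put $H_0=H(T_0,\ba_0)$ and $\A=\A(T_0)$. Let $N$ be sufficiently divisible, let $b\geq1$, and set
\[
T=T_0^N,\qquad\ba=T^b\ba_0,\qquad H=T^bH_0,\qquad y_k=T^k\ba/\ba.
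\]
Let $Y$ be the Zariski closure of the group generated by the $y_k$. For suitable $\Gamma$ and $\Omega$, the following hold.
\begin{enumerate}
\item[(i)] With $\sigma(y)=T(\ba y)/\ba$, the pair $(Y,\sigma)$ is an affine orbit. The coset $\ba Y$ does not depend on $b$.
\item[(ii)] If $(\mu_a)_{a\in\A}$ is finitely supported and $\prod_a y_{ak}^{\mu_a}=1$ for sufficiently divisible $k$, then the character $\sum_a\mu_a$ is trivial on $H$. In particular, $H\subset Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be the number of roots of unity in $K=\mathbb Q(\ba_0)$. For sufficiently divisible $N$, we have $N\geq n$ and $T^2\equiv T\bmod w$, and the non-zero eigenvalues of $T$ generate a torsion-free group $\Omega$. The coordinates of $T^2\ba_0/T\ba_0$ are $w$-th powers in $K^\star$, so they generate a torsion-free group $\Gamma$. All $y_k$ lie in $\Gamma^n$, so $Y$ is a torus.

Since $Ty_k=y_{k+1}/y_1$, the torus $Y$ is stable under $T$. It lies in the image of $T_0^n$, on which $T$ is an isogeny. Thus $(Y,\sigma)$ is an affine orbit. By \eqref{eq:SML}, $\ba Y$ is the smallest coset containing any given tail of $(T^k\ba_0)$. This proves (i).

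In (ii), the family $(\mu_aT^b)$ is a resonance of $(T_0,\ba_0)$. Hence $\sum_a\mu_aT^{ak+b}$ is trivial on $H_0$ for $k=k_0,2k_0,\ldots$, with $k_0$ suitable. As $Nb\geq n$, this sequence of characters of $H_0$ is an exponential polynomial with non-zero frequencies on all of $\{0,k_0,2k_0,\ldots\}$. It therefore vanishes at $k=0$ too, which is the first assertion. Applying it to a single character trivial on $Y$ gives $H\subset Y$.
\end{proof}

\section{A vanishing theorem}\label{sec:vanishing}

\subsection{Asymptotic fields}

We use a valued field of the kind introduced by Robinson (see \cite{LR}). Let $\U$ be a non-principal ultrafilter on $\N$, and let $\vartheta_j\to+\infty$. ``Almost all $j$'' refers to $\U$. For a complex sequence $s=(s_j)$, put
\[
\nu(s)=\lim_{\U}-\log|s_j|/\vartheta_j.
\]
The sequences with $\nu>-\infty$, modulo those with $\nu=+\infty$, form a field on which $\nu$ is a valuation. We denote its completion by $\F$. It contains $\C$ as a trivially valued subfield.

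We need two consequences of the Subspace Theorem, from Evertse \cite[Theorems 1 and 2]{Ev84}. Let $u_1,\ldots,u_r$ range over a finitely generated subgroup of $\Q^\star$.
\begin{enumerate}
\item[(E1)] Up to a common factor, $\sum u_i=0$ has finitely many solutions without a vanishing proper subsum.
\item[(E2)] For $\varepsilon>0$, if no non-empty subsum vanishes, then $|\sum u_i|\gg_\varepsilon\max|u_i|\,e^{-\varepsilon\max h(u_i)}$.
\end{enumerate}
Such results were applied to Mahler's method in \cite{Ni94,CZ05}.

\begin{lem}\label{lem:monomial}
Let $(p_j)$ be points of a torus with $x^\mu(p_j)\in\Gamma$ and $h(x^\mu(p_j))=O(\vartheta_j)$ for all $\mu$. Let $q\in\Q[M]$ be non-zero. Assume that, for distinct $\mu,\mu'$ in its support, $x^{\mu-\mu'}(p_j)$ is not constant on a set of $\U$. Then $\nu(q(p_j))$ is the minimum of $\nu(x^\mu(p_j))$ over the support of $q$.
\end{lem}

\begin{proof}
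By (E1), no subsum of $q(p_j)$ vanishes, for almost all $j$. Apply (E2) and the triangle inequality.
\end{proof}

By \eqref{eq:SML}, the lemma applies to $p_j=y_j$ for every ultrafilter. This gives the following.

\begin{coro}\label{cor:dense}
On an affine orbit, every non-zero $R\in E$ is defined and non-zero at $y_k$ for all large $k$. If the orbit has type $\theta$, then $-\log|R(y_k)|/\theta(k)\to\omega(R)$.
\end{coro}

\subsection{Synchronized orbits}

Let $(Y_c,\sigma_c)$, $1\leq c\leq r$, be affine orbits of types $\theta_c(k)=k^{d_c}\rho_c^k$. We call this family \emph{separated} if, for $c\neq c'$, either $\log\rho_c/\log\rho_{c'}\notin\mathbb Q$, or else $\rho_c=\rho_{c'}$ and $d_c\neq d_{c'}$. Following an idea of van der Poorten developed in \cite{AF18}, we iterate the maps at different speeds. For large integers $l$, put
\[
t_c(l)=\frac{l-d_c\log l}{\log\rho_c},\qquad k_c(l)=\lfloor t_c(l)\rfloor,\qquad y(l)=(y_{c,k_c(l)})_c\in\prod_cY_c.
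\]
Then $\theta_c(k_c(l))\asymp e^l$. Let $M_c^u\subset M_c$ be the saturated subgroup of those $\mu$ for which $k\mapsto x^\mu(y_{c,k})\in\Gamma$ is a polynomial map. Put $M^u=\bigoplus_cM_c^u$.

\begin{thm}\label{thm:vanishing}
Assume that the family is separated. Consider finitely many equations $x^\mu(y(l))=\gamma$, with $\mu\in\bigoplus_cM_c$, $\mu\notin M^u$ and $\gamma\in\Gamma$. The integers $l$ satisfying none of them form a set with bounded gaps.
\end{thm}

\begin{proof}
After composition with a suitable homomorphism $\Gamma\to\Z$, each equation implies one of the form
\begin{equation}\label{eq:exppoly}
\sum_c\sum_{\lambda\in\Omega}p_{c,\lambda}(k_c(l))\,\lambda^{k_c(l)}=0.
\end{equation}
Here the sum is finite, the $p_{c,\lambda}$ are polynomials, and $p_{c_0,\lambda_0}\neq0$ for some $c_0$ and some $\lambda_0\neq1$.

Suppose that the solutions cover arbitrarily long intervals. Color each solution $l$ by an equation it satisfies, and by the quarters of $[0,1)$ containing the fractional parts of the $t_c(l)$. Let $R$ and $e_0$ be large. By van der Waerden's theorem, there are a color, an integer $e\geq e_0$, and arbitrarily large $l$, such that $l,l+e,\ldots,l+Re$ all have this color. For large $l$, consecutive values of $k_c$ along this progression differ by an integer within $1/3$ of $e/\log\rho_c$. Call this integer $e_c$. Then $k_c(l+ie)=k_c(l)+ie_c$ for $0\leq i\leq R$.

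Along the progression, the left side of \eqref{eq:exppoly} is an exponential polynomial in $i$ with frequencies $\lambda^{e_c}$. Its order is bounded independently of $e$ and $l$, so it is identically zero if $R$ is large.

Suppose that $\lambda^{e_c}=\lambda_0^{e_{c_0}}$ for one of its terms. Then $e_c/e_{c_0}$ lies in a fixed finite set of rational numbers. For large $e_0$, this forces $\rho_c=\rho_{c_0}$. Hence $e_c=e_{c_0}$ and $\lambda=\lambda_0$. We deduce that
\[
\sum_{\rho_c=\rho_{c_0}}p_{c,\lambda_0}(k_c(l)+ie_c)\,\lambda_0^{k_c(l)}=0
\]
identically in $i$. The leading coefficient gives $\sum_{c\in I}a_c\lambda_0^{k_c(l)}=0$, for a fixed non-empty set $I$ and fixed $a_c\neq0$. The $d_c$, $c\in I$, are distinct, so $|k_c(l)-k_{c'}(l)|\to\infty$ for distinct $c,c'\in I$. At a place where $|\lambda_0|\neq1$, one term dominates the others. This is a contradiction.
\end{proof}

\section{Mahler's method in families}\label{sec:families}

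\subsection{Pure systems}

Let $(Y,\sigma)$ be an affine orbit of type $\theta$. The map $\sigma$ extends to the completion $\widehat E$ of $E$ for $\omega$. Put $M^0=\{\mu\in M:h(x^\mu(y_k))=o(\theta(k))\}$.

\begin{defi}
An element of $\widehat E$ is \emph{pure} if, after multiplication by a monomial, it lies in the closure of $\Q(M^0)[v_1,\ldots,v_g]$, for some monomials $v_i$ of positive valuation. A \emph{pure system} is a vector $\Psi\in\widehat E^m$ with pure coordinates such that $\sigma\Psi=A\Psi$, where $A\in\GL_m(E)$ is defined and invertible at every $y_k$.
\end{defi}

Products of pure elements are pure. Write $A_k(y)=A(\sigma^{k-1}y)\cdots A(y)$. Since $\sum_{i\leq k}\theta(i)=O(\theta(k))$, we have
\begin{equation}\label{eq:height}
h\big(A_k(1)^{\pm1}\big)=O(\theta(k)),\qquad\log\|A_k(1)^{\pm1}\|=O(\theta(k)).
\end{equation}

A rational map $S$ from $Y$ to a Grassmannian is \emph{invariant} if $S(\sigma y)=A(y)S(y)$. Such a map is defined at $y_k$ for large $k$, by Corollary \ref{cor:dense}. The formula $S(y)=A_k(y)^{-1}S(\sigma^ky)$ then shows that it is defined at every $y_k$, including $y_0=1$.

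The \emph{envelope} of $\Psi$ is the smallest subspace $S\subset E^m$ such that $\Psi\in S\otimes_E\widehat E$. The envelope of $\sigma\Psi=A\Psi$ is $AS$, and it is contained in the span of $\sigma S$, which has the same dimension. Thus $S$ defines an invariant map to a Grassmannian.

We next give $\Psi$ values along the orbit. A complex sequence $(s_k)$ \emph{has expansion} $\Phi\in\widehat E$ if
\[
\liminf_{k\to\infty}-\log|s_k-R(y_k)|/\theta(k)\ \geq\ \omega(\Phi-R)\qquad\text{for all }R\in E.
\]
By Corollary \ref{cor:dense}, it suffices that the left side tend to infinity as $R\to\Phi$. Expansions are compatible with sums and products.

\begin{lem}\label{lem:values}
Let $\Psi$ be a pure system with envelope $S$. There is a unique sequence $\Psi[k]\in\C^m$, $k\geq0$, with expansion $\Psi$ and such that $\Psi[k+1]=A(y_k)\Psi[k]$. Moreover, $\Psi[0]\in S(1)$.
\end{lem}

\begin{proof}
By \eqref{eq:height}, a solution of the recurrence with expansion $0$ is zero. This gives uniqueness.

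Let $R\in E^m$ satisfy $\omega(\Psi-R)\geq p$, with $p$ large. Then $\omega(\sigma R-AR)\geq p-O(1)$. By Corollary \ref{cor:dense} and \eqref{eq:height},
\[
A_{k+1}(1)^{-1}R(y_{k+1})-A_k(1)^{-1}R(y_k)=O\big(e^{-(p-C)\theta(k)}\big),
\]
with $C$ independent of $p$. Hence $A_k(1)^{-1}R(y_k)$ converges, and the same estimates show that its limit $\xi$ is independent of $R$. Put $\Psi[k]=A_k(1)\xi$. Then $\Psi[k]-R(y_k)=O(e^{-(p-C')\theta(k)})$, so this sequence has expansion $\Psi$.

Let $\Pi$ be a projector of $E^m$ onto $S$. Then $\Psi[k]-\Pi(y_k)\Psi[k]$ has expansion $0$. Thus $\Psi[0]$ is the limit of the vectors $A_k(1)^{-1}\Pi(y_k)\Psi[k]$, which lie in $S(1)$ for large $k$.
\end{proof}

\subsection{Statement of the theorem for families}

\begin{thm}\label{thm:families}
Let $\Psi_1,\ldots,\Psi_r$ be pure systems on a separated family of affine orbits, with envelopes $S_1,\ldots,S_r$. Put $\xi=\bigotimes_c\Psi_c[0]$. For every number field $K$, there is $C>0$ such that
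\[
|\tau(\xi)|\geq e^{-C(1+h(\tau))}
\]
for every linear form $\tau$ with coefficients in $K$ that does not vanish identically on $\bigotimes_cS_c(1)$.
\end{thm}

Together with Lemma \ref{lem:values}, this shows that $\bigotimes_cS_c(1)$ is the smallest subspace defined over $\Q$ that contains $\xi$.

\section{Proof of Theorem \ref{thm:families}}\label{sec:proof}

\subsection{The auxiliary function}

Let $K\subset\C$ be a number field. Consider the sequences $s$ in $K$ for which $\bar h(s)=\lim_\U h(s_j)/\vartheta_j$ is finite. If $s_j\neq0$ for almost all $j$, Liouville's inequality gives
\begin{equation}\label{eq:liouville}
|\nu(s)|\leq[K:\mathbb Q]\,\bar h(s).
\end{equation}
So these sequences, up to equality for almost all $j$, form a subfield $\K$ of $\F$.

The next proposition is the transcendence step. It is a field-theoretic form of Mahler's auxiliary construction, with two degree parameters as in \cite{LvdP82,AF18,AF26}.

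\begin{prop}\label{prop:free}
Let $K_0\subset\K$ be a subfield on which $\bar h=0$. Let $v_1,\ldots,v_g\in\K^\star$ have positive valuation, and let $\R$ be the closure of $K_0[v]$ in $\F$. If $t_1,\ldots,t_e\in\K$ are algebraically independent over $K_0(v)$, then they are algebraically independent over $\R$.
\end{prop}

\begin{proof}
Put $\varepsilon=\min\nu(v_i)$, and fix an integer $C$ with $C\varepsilon>[K:\mathbb Q]\sum\bar h(v_i)$. Let $\mathcal D_N\subset\K$ be the $K_0$-span of the monomials in $v$ of degree at most $N$. For large $N$, its dimension is a polynomial in $N$ of degree at most $g$. Hence $\dim\mathcal D_{CN}\leq2C^g\dim\mathcal D_N$ for large $N$. Put $\R_N=\{s\in\R:\nu(s)\geq N\varepsilon\}$. Since $K_0$ is trivially valued by \eqref{eq:liouville}, we have $\R=\mathcal D_N+\R_N$.

Suppose that $t$ satisfies a non-zero polynomial equation of degree $\delta_0$ over $\R$. There are $a=\binom{\delta+e}{e}$ monomials $t^\kappa$ of degree at most $\delta$. Over the field of fractions of $\R$, they span a space of dimension $b\leq a-\binom{\delta-\delta_0+e}{e}$. Fix $\delta$ so large that $a>2C^gb$. Clearing denominators, write
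\[
t^\kappa=\sum_{i=1}^br_{\kappa,i}u_i,\qquad r_{\kappa,i}\in\R,\quad u_i\in\F.
\]
For large $N$, we have $a\dim\mathcal D_N>b\dim(\R/\R_{CN})$. So there are $q_\kappa\in\mathcal D_N$, not all zero, such that $\sum_\kappa q_\kappa r_{\kappa,i}\in\R_{CN}$ for every $i$.

The element $q=\sum q_\kappa t^\kappa$ of $\K$ is non-zero, since $t$ is algebraically independent over $K_0(v)$. It satisfies
\[
\nu(q)\geq CN\varepsilon+\min_i\nu(u_i),\qquad\bar h(q)\leq N\sum_i\bar h(v_i)+\delta\sum_i\bar h(t_i).
\]
For large $N$, this contradicts \eqref{eq:liouville}.
\end{proof}

\subsection{Regularity and linear disjointness}

A family $(x_i)$ in a valued field is \emph{orthogonal} over a subfield $F$ if the valuation of every finite sum $\sum a_ix_i$, $a_i\in F$, is the least valuation of its terms. It is enough to check this on a subring with field of fractions $F$, and the property passes to the closure of $F$.

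The first lemma is a version, for affine orbits, of Brechler's rational--transcendental dichotomy \cite{Br26}. Our proof uses ramification.

\begin{lem}\label{lem:regular}
If $\Psi$ is a pure system, then $E$ is algebraically closed in $E(\Psi)$.
\end{lem}

\begin{proof}
The algebraic closure $E'$ of $E$ in $E(\Psi)$ is finite over $E$, and $\sigma E'\subset E'$. Monomials representing $M/MT$ form a basis of $E$ over $\sigma E=\Q(MT)$. They are orthogonal over $\sigma E$, hence over $\sigma\widehat E$. So $E\otimes_{\sigma E}\sigma E'\to E'$ is injective, and it is bijective by comparing degrees. Thus the normalization $Y'\to Y$ of $Y$ in $E'$ is isomorphic to its pull-back by the \'etale map $\sigma$.

Let $q\in\Q[M]$ be a reduced equation of the branch divisor. Then $\sigma q$ is another one, so $\sigma q=ax^\beta q$ with $a\in\Q^\star$ and $\beta\in M$. The map $\mu\mapsto\mu T-\beta$ permutes the support of $q$. Hence, for $\mu,\mu'$ in the support, some power of $\sigma$ fixes $x^{\mu-\mu'}$. By \eqref{eq:SML}, $\mu=\mu'$. So $q$ is a unit, and $Y'\to Y$ is \'etale by purity of the branch locus.

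Connected finite \'etale covers of a torus are Kummer covers, so $E'$ is generated by roots of monomials. Suppose that $x^\mu=g^e$ with $g\in\widehat E$. Approximate $g$ by a quotient of Laurent polynomials, and keep the terms of least valuation in each of them. This gives $x^\mu=g_0^e$ with $g_0\in E$. Hence $g\in E$, and $E'=E$.
\end{proof}

\begin{lem}\label{lem:disjoint}
Let $F_0\subset F$ be subfields of $\F$, with $F_0$ trivially valued. Let $(x^\beta)_{\beta\in M'}$ be a subgroup of $\F^\star$ that is orthogonal over $F$. Then $F$ and the closure of $F_0(M')$ are linearly disjoint over $F_0$.
\end{lem}

\begin{proof}
A finite-dimensional $F_0$-subspace of $F$ has a basis $(a_i)$ adapted to its filtration by $\nu$. This basis is orthogonal over $F_0$. For $q_i=\sum_\beta q_{i,\beta}x^\beta\in F_0[M']$, we get
\[
\nu\Big(\sum_ia_iq_i\Big)=\min_{q_{i,\beta}\neq0}\nu(a_ix^\beta)=\min_i\nu(a_iq_i).
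\]
So $(a_i)$ is orthogonal, hence linearly independent, over the closure of $F_0(M')$.
\end{proof}

\subsection{End of the proof}

\subsubsection*{Field of definition}
Let $A_c$ be the matrix of $\Psi_c$. Write $\Psi_c=R_c\Psi_c'$, where the columns of $R_c$ form a basis of $S_c$. The coordinates of $\Psi'_c$ lie in $L_c=E_c(\Psi_c)$ and are linearly independent over $E_c$.

Enlarge $K$ so that it contains $\Gamma$, and so that $A_c$, $R_c$ and a close rational approximation of $\Psi_c$ are defined over $K$. The group $\mathrm{Gal}(\Q/K)$ acts isometrically on $\widehat E_c$ through the coefficients, and commutes with $\sigma_c$. The difference $\Xi$ between $\Psi_c$ and a conjugate is a solution of the same system, with large valuation. Since $\omega(\Xi)\geq\rho_c\,\omega(\Xi)-O(1)$, it is zero. We may therefore average approximations of $\Psi_c$ over their conjugates. It follows that, up to monomial factors, the coordinates of $\Psi_c$ lie in the closure of $K(M_c^0)[v_c]$, for a finite set $v_c$ of monomials of positive valuation. We enlarge $v_c$ so that it generates $M_c$.

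\subsubsection*{Choice of the iterates}
Suppose that the theorem fails. Then there are linear forms $\tau_j$ over $K$, not vanishing on $\bigotimes S_c(1)$, such that
\[
|\tau_j(\xi)|<e^{-jh_j},\qquad h_j=1+h(\tau_j).
\]
There are countably many pairs $(\mu,\gamma)$. By Theorem \ref{thm:vanishing} and a diagonal argument, we can choose integers $l_j$, for large $j$, with
\[
j^{1/4}h_j\leq e^{l_j}\leq j^{1/2}h_j,
\]
such that $x^\mu(y(l_j))$ takes each value finitely often whenever $\mu\notin M^u$.

Form $\F$ and $\K$ with $\vartheta_j=e^{l_j}$. By Corollary \ref{cor:dense}, evaluation at $y(l_j)$ embeds $E_c$ in $\F$, and $\nu$ restricts to a positive multiple of $\omega$. The embedding extends to $\widehat E_c$, and sends $\Psi_c$ to the class of $(\Psi_c[k_c(l_j)])_j$.

Put $\tau'_j=\tau_j\circ\bigotimes_cA_{c,k_c(l_j)}(1)^{-1}$. By \eqref{eq:height}, this sequence defines a linear form $\tau'$ over $\K$. Since $jh_j/\vartheta_j\to\infty$,
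\begin{equation}\label{eq:relation}
\tau'\Big(\bigotimes_cR_c\Psi'_c\Big)=0\quad\text{in }\F.
\end{equation}

\subsubsection*{Independence of the factors}
Inside $\F$, let $E=E_1\cdots E_r$ and $L=L_1\cdots L_r$. Let $\Lambda$ be the group of those $\mu$ for which $x^\mu(y(l_j))$ is constant on a set of $\U$. Then $\Lambda\subset M^u$. By Lemma \ref{lem:monomial}, monomials that are distinct modulo $\Lambda$ are orthogonal over $\Q$.

Write $M_c=M_c^u\oplus M_c'$. Let $F_c$ be the closure of the field generated by $\Q(M_c^u)$ and the $E_{c'}$, $c'\neq c$. By the above, the monomials of $M'_c$ are orthogonal over $F_c$. The field $\Q(M_c^u)$ is trivially valued. By Lemma \ref{lem:disjoint}, $F_c$ and $\widehat E_c$ are linearly disjoint over $\Q(M_c^u)$. Hence $L_c$ is linearly disjoint over $E_c$ from $EL_1\cdots L_{c-1}\subset F_cE_c$.

By induction on $c$ and Lemma \ref{lem:regular}, the extension $L/E$ is regular, and the coordinates of $\bigotimes\Psi'_c$ are linearly independent over $E$.

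\subsubsection*{Contradiction}
Apply Proposition \ref{prop:free}, with $K_0$ generated by the fields $K(M_c^0)$ and with $v=\bigcup v_c$. It shows that $\Q\K$ and $L$ are free over $E$. Since $L/E$ is regular, they are linearly disjoint over $E$ \cite[Chapter VIII, Theorem 4.12]{Lang}. Thus \eqref{eq:relation} forces $\tau'\circ\bigotimes R_c=0$ in $\K$.

For almost all $j$, the form $\tau'_j$ therefore vanishes on $\bigotimes S_c(y_{c,k_c(l_j)})$. By invariance, $\tau_j$ vanishes on $\bigotimes S_c(1)$. This contradiction proves Theorem \ref{thm:families}.\qed

\section{Reduction to pure systems}\label{sec:reduction}

In this section, $T$, $\ba$, $H$ and $(Y,\sigma)$ are as in Lemma \ref{lem:normal}, and the last assertion of Lemma \ref{lem:growth} holds for $T$. We consider a solution $\f$ of a $T$-Mahler system for which $\ba$ is regular. We take $b$ so large that the orbit of $\ba$ lies in a polydisc of convergence of $\f$. We assume that $\f$ does not vanish identically on $\ba Y$.

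\subsection{Factorization}

Let $\theta_1,\ldots,\theta_s$ be the distinct types of the variables, in increasing order of growth. Let $e_i\in M$ be the $i$-th coordinate character of $Y$. Let $M_j$ be the saturation in $M$ of the group generated by the $e_i$ such that $z_i$ has type at most $\theta_j$. Put $M_0=0$ and $E_j=\Q(M_j)$.

By Lemma \ref{lem:growth}, $M_j$ is stable under $T$. For $j\geq1$, the corresponding quotient $Y_j$ of $Y$ is an affine orbit of type $\theta_j$. We have $M_{j-1}\subset M_j^0$, and the valuation $\omega_j$ of this orbit is positive on the $e_i$ of type $\theta_j$.

Some linear form on $M$ is positive on all the $e_i$, namely $\mu\mapsto-\log|x^\mu(y_k)|$ for large $k$. So we can substitute $z_i=\alpha_ix^{e_i}$ in any power series, and obtain a formal series in the $x^\mu$. Let $\cO_j$ be the integral domain generated by $\Q[M_j]$ and by the series obtained in this way from elements of $\Q\{\z\}$ involving only variables of type at most $\theta_j$. It is stable under $\sigma$, and each of its elements converges absolutely at $y_k$ for large $k$.

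Let $\f^{(s)}\in\cO_s^m$ and $A^{(s)}\in\GL_m(E_s)$ be the images of $\f$ and $A$.

\begin{prop}\label{prop:factor}
There are vectors $\f^{(j)}\in\cO_j^{m_j}$, matrices $A^{(j)}\in\GL_{m_j}(E_j)$, and matrices $\Phi^{(j)}$ with pure entries in $\widehat E_j$, such that $\f^{(0)}=A^{(0)}=1$ and, for $1\leq j\leq s$,
\begin{equation}\label{eq:factor}
\sigma\f^{(j)}=A^{(j)}\f^{(j)},\qquad\f^{(j)}=\Phi^{(j)}\f^{(j-1)},\qquad\sigma\Phi^{(j)}=A^{(j)}\Phi^{(j)}(A^{(j-1)})^{-1}.
\end{equation}
The middle identity is meant coefficientwise, in the monomials of a complement of $M_{j-1}$ in $M_j$. If all $A^{(j)}$ are defined and invertible along the orbit, then
\begin{equation}\label{eq:value}
\f(\ba)=\Phi^{(s)}[0]\cdots\Phi^{(1)}[0].
\end{equation}
\end{prop}

\begin{proof}
We use descending induction on $j$. Write $\omega=\omega_j$ and $\theta_j(k)=k^d\rho^k$. Choose a splitting $M_j=M_{j-1}\oplus M'$, and expand
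\[
\f^{(j)}=\sum_{\beta\in M'}g_\beta x^\beta,\qquad g_\beta\in\cO_{j-1}^{m_j}.
\]
For each $p$, only finitely many terms have $\omega(\beta)\leq p$. Let $W_p$ be the $E_{j-1}$-span of the coordinates of these $g_\beta$. Since $T$ is injective on $M_j/M_{j-1}$ and multiplies $\omega$ by $\rho$, the corresponding space for $\sigma\f^{(j)}$ and the bound $\rho p$ is $E_{j-1}\sigma(W_p)$.

Let $\lambda:E_{j-1}\cO_{j-1}\to E_{j-1}$ be a linear form, and apply it coefficientwise. This commutes with multiplication by Laurent polynomials. So $\lambda(\sigma\f^{(j)})=A^{(j)}\lambda(\f^{(j)})$ in $\widehat E_j^{m_j}$. If $\lambda$ vanishes on $\sigma(W_p)$, the left side has valuation greater than $\rho p$. Then $\lambda(\f^{(j)})$ has valuation greater than $\rho p-C$, where $C$ depends only on $A^{(j)}$. Therefore
\[
W_{\rho p-C}\subset E_{j-1}\sigma(W_p).
\]
For large $p$, this gives $\dim W_{p+1}\leq\dim W_p$. So the $W_p$ stabilize at a finite-dimensional space $W$, and $W=E_{j-1}\sigma(W)$.

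Take for $\f^{(j-1)}$ a basis of $W$ in $\cO_{j-1}$. For $j=1$, we have $W=\Q$ and take $\f^{(0)}=1$. This defines $A^{(j-1)}$. Write $g_\beta=\Phi_\beta\f^{(j-1)}$ with $\Phi_\beta$ over $E_{j-1}$, and put $\Phi^{(j)}=\sum\Phi_\beta x^\beta$. Applying the linear forms dual to the basis gives the last identity of \eqref{eq:factor}. Modulo $M_{j-1}$, the exponents $\beta$ lie in finitely many translates of the monoid generated by the $e_i$ of type $\theta_j$. Hence the entries of $\Phi^{(j)}$ are pure.

By Cauchy's estimates, for every $p$,
\[
\f^{(j)}(y_k)=\Big(\sum_{\omega(\beta)\leq p}\Phi_\beta x^\beta\Big)(y_k)\,\f^{(j-1)}(y_k)+O(e^{-p\theta_j(k)}).
\]
Also $\f^{(j-1)}(y_k)=O(e^{\theta_j(k)})$. Thus $\f^{(j)}(y_k)-\Phi^{(j)}[k]\f^{(j-1)}(y_k)$ has expansion $0$. For large $k$, it satisfies the recurrence with matrix $A^{(j)}(y_k)$, so it vanishes by \eqref{eq:height}. We obtain $\f(T^k\ba)=\Phi^{(s)}[k]\cdots\Phi^{(1)}[k]$ for large $k$. The recurrences carry this identity back to $k=0$.
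\end{proof}

Increasing $b$ moves the base point along the orbit and only rescales the monomials. By Corollary \ref{cor:dense}, we may therefore assume the following from now on. There is $q\in\Q[M]$, non-zero at every $y_k$, such that all $A^{(j)}$ are defined and invertible wherever $q\neq0$.

\subsection{Grouping the factors}\label{sec:group}

Partition $\{1,\ldots,s\}$ into classes $c$ according to the commensurability of the types $\theta_j(k)=k^{d_j}\rho_j^k$. Choose positive integers $b_j$ such that $\rho_j^{b_j}=\rho_{j'}^{b_{j'}}$ whenever $\rho_j$ and $\rho_{j'}$ are multiplicatively dependent. Let $Z_c$ be the join of the $(Y_j,\sigma^{b_j})$, $j\in c$. It has type $k^{d_j}\rho_j^{b_jk}$, and the $Z_c$ form a separated family.

The valuation of $Z_c$ restricts to a positive multiple of $\omega_j$ on $E_j$. So $\Psi_c=\bigotimes_{j\in c}\Phi^{(j)}$ is a pure system on $Z_c$, and $\Psi_c[0]=\bigotimes_{j\in c}\Phi^{(j)}[0]$. Let $S_c$ be its envelope.

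Fix $j_c\in c$, and put $a_j=b_j/b_{j_c}\in\A$ for $j\in c$. By Lemma \ref{lem:normal}(ii), the diagonal map $H\to\prod_{j\in c}Y_j$ takes values in $Z_c$. So $S_c(y)$ is defined for $y\in H$ near $1$. Let $\pi$ be the linear map sending $\Phi_s\otimes\cdots\otimes\Phi_1$ to the matrix product $\Phi_s\cdots\Phi_1\in\C^m$, and put
\[
V(y)=\pi\Big(\bigotimes_cS_c(y)\Big).
\]
By \eqref{eq:value} and Theorem \ref{thm:families},
\begin{equation}\label{eq:smallest}
V(1)\text{ is the smallest subspace defined over $\Q$ that contains }\f(\ba).
\end{equation}
To lift relations, we must rule out a drop in the dimension of $V(y)$ at $y=1$.

\begin{prop}\label{prop:rank}
The dimension of $V(y)$ is constant for $y\in H$ near $1$.
\end{prop}

The difficulty is that the spaces $S_c$ are invariant under maps that do not preserve the diagonal. We shall build a common connection for them, one eigenvalue at a time.

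\subsection{Local frames}

The next lemma uses the Zariski closure of a cocycle, as in the Galois theory of difference equations \cite{vdPS}.

\begin{lem}\label{lem:frame}
Let $(Z,\sigma)$ be an affine orbit, with isogeny $T$. Let $U\subset Z$ be a $T$-stable subtorus on which no eigenvalue of $T$ is a root of unity. Let $G'$ and $G''$ be products of general linear groups. Let $A=(A',A'')$ be a rational map from $Z$ to $G'\times G''$, defined along the orbit, with $A'$ invariant under translation by $U$.

Then there is a holomorphic germ $C=(C',C''):(Z(\C),1)\to G'(\C)\times G''(\C)$, with $C'$ constant along $U$, such that
\[
S(z)=C(z)S(1)
\]
for every invariant map $S$ from $Z$ to a Grassmannian of an algebraic representation of $G'\times G''$.
\end{lem}

\begin{proof}
Let $\mathcal P\subset Z\times G'\times G''$ be the Zariski closure of $\{(y_k,A_k(1)):k\geq k_0\}$, with $k_0$ so large that $\mathcal P$ no longer depends on it. By Corollary \ref{cor:dense}, every component of $\mathcal P$ dominates $Z$. By density, $S(z)=gS(1)$ for all $(z,g)\in\mathcal P$ such that $S$ is defined at $z$. Let $\mathcal P'$ be the closure of the image of $\mathcal P$ in $Z\times G'$.

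We claim that $\mathcal P'$ is stable under $U$. Let $E$ and $E'$ be the function fields of $Z$ and $Z/U$. Let $I_\delta$ be the space of polynomials $F(z,g')$ over $E$, of degree at most $\delta$ in the entries of $g'$, such that $F(y_k,A'_k(1))=0$ for all large $k$. These spaces exhaust the ideal of the generic fiber of $\mathcal P'\to Z$. Each is stable under $F\mapsto F(\sigma z,A'(z)g')$. So a Pl\"ucker vector $p$ of $I_\delta$ satisfies
\[
\sigma p=uLp,
\]
where $u\in E^\star$ and $L$ is an invertible matrix over $E'$.

Split the character group of $Z$ as $M(Z/U)\oplus M(U)$. Normalize $p$ to have coprime entries in the factorial ring $E'[M(U)]$. Since $\sigma$ is a finite injective endomorphism of this ring, the entries of $\sigma p$ are coprime. So are those of $Lp$. Hence $u$ is a unit, and the support $\Sigma\subset M(U)$ of $p$ satisfies $\Sigma T=\Sigma+\beta$ for some $\beta$. Differences of elements of $\Sigma$ are then periodic under $T$, hence zero. Thus $I_\delta$ is defined over $E'$, and the claim follows.

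Choose a component $\mathcal P'_0$ of $\mathcal P'$, and a component $\mathcal P_0$ of $\mathcal P$ dominating it. By generic smoothness and Corollary \ref{cor:dense}, for large $k$ there is a smooth point of $\mathcal P_0$ above $y_k$, with smooth image in $\mathcal P'_0$, at which the maps $\mathcal P_0\to\mathcal P_0'\to Z$ are submersions. In a splitting $Z\simeq(Z/U)\times U$, the variety $\mathcal P_0'$ is a product with $U$. So it has a local holomorphic section through the image of this point, constant along $U$. Lift it to a local section $z\mapsto(z,\widetilde C(z))$ of $\mathcal P_0$. Then $C(z)=A_k(z)^{-1}\widetilde C(\sigma^kz)$ has the required properties.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rank}}

Put $G=\prod_{j=0}^s\GL_{m_j}$ and $\mathbf A=(A^{(0)},\ldots,A^{(s)})$. Let $g\in G$ act on the $j$-th tensor factor by $\Phi\mapsto g_j\Phi g_{j-1}^{-1}$. Then $G^c$ acts factor by factor on the space containing $\Psi_c$, and the matrix of $\Psi_c$ is $(\mathbf A_{b_j})_{j\in c}$. When the same $g$ acts on all factors,
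\begin{equation}\label{eq:equiv}
\pi(g\cdot w)=g_s\,\pi(w)\,g_0^{-1}.
\end{equation}
The dimension of $V(y)$ is the rank of a rational matrix defined at $1$. It suffices to show that its rank at $1$ is the generic one.

If $\A=\{1\}$, all classes are singletons. Then $V$ is defined on $Y$, and each envelope is invariant under $\sigma$ itself. By \eqref{eq:equiv}, $\dim V(y_k)$ is independent of $k$. By Corollary \ref{cor:dense}, it is the generic dimension on $Y$, and we are done. From now on, assume $\A\neq\{1\}$.

\subsubsection*{Step 1: decomposition of a tangent vector}
Choose $\partial\in\mathrm{Lie}\,H(\C)$ whose one-parameter subgroup is Zariski dense in $H$. Write $\partial=\sum\partial_\lambda$ along the generalized eigenspaces of $T$ on $\mathrm{Lie}\,Y(\C)$. We claim that $\partial_1=0$.

Let $\mu\in M$ satisfy $\mu(T-1)^n=0$. Then $x^\mu(y_k)\in\Gamma$ is a polynomial in $k$ of degree at most $n$, without constant term. Choose $a\in\A\setminus\{1\}$, and a non-zero rational multiple $\sum n_iX^i\in\Z[X]$ of $\prod_{e=1}^n(X-a^e)$. Then $\prod_ix^{n_i\mu}(y_{a^ik})=1$ for sufficiently divisible $k$, while $\sum n_i\neq0$. By Lemma \ref{lem:normal}(ii), $\mu$ is trivial on $H$. This proves the claim.

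Let $\Sigma$ be the set of eigenvalues $\lambda\neq1$ of $T$ on $Y$, viewed in the multiplicative group $\Omega\otimes\mathbb Q$. The group $\A$ acts freely, by exponentiation, on the non-trivial elements of $\Omega\otimes\mathbb Q$. Put $\partial_\lambda=0$ for $\lambda\notin\Sigma$. Choose a representative $\kappa\in\Sigma$ in each $\A$-orbit that meets $\Sigma$.

\subsubsection*{Step 2: one orbit of eigenvalues}
Fix such a $\kappa$, and define the finite sets
\[
B_0=\{e\in\A:\kappa^{1/(ea_j)}\in\Sigma\text{ for some }j\},\qquad B=\{ea_j:e\in B_0,\ 1\leq j\leq s\}.
\]
For sufficiently divisible $N'$, let $Z\subset Y^B$ be the join of the $(Y,\sigma^{N'a})$, $a\in B$. By Lemma \ref{lem:normal}(ii), it contains the diagonal image of $H$. The component of the diagonal vector $(\partial)_{a\in B}$ for the eigenvalue $\kappa^{N'}$ is
\[
\eta=(\partial_{\kappa^{1/a}})_{a\in B}\in\mathrm{Lie}\,Z(\C).
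\]
Let $U\subset Z$ be the subtorus whose Lie algebra is the sum of the generalized eigenspaces for the conjugates of $\kappa^{N'}$. Then $\eta$ is tangent to $U$.

Put $B'=\{a\in B:\kappa^{1/a}\notin\Sigma\}$. For $a\in B'$, neither $\kappa^{N'}$ nor any of its conjugates is an eigenvalue of $T^{N'a}$ on $Y$. So $U$ projects trivially to the $a$-th copy of $Y$. We can thus apply Lemma \ref{lem:frame} to $(\mathbf A_{N'a})_{a\in B}$, with $G'=G^{B'}$ and $G''=G^{B\setminus B'}$. We obtain a germ $(C_a)_{a\in B}$. For $a\in B$ and $y\in H$ near $1$, put
\[
D_{\kappa^{1/a}}(y)=\big((\eta C_a)\,C_a^{-1}\big)(y,\ldots,y)\in\mathrm{Lie}\,G(\C).
\]
This is holomorphic in $y$, and is zero when $\kappa^{1/a}\notin\Sigma$.

Let $c$ be a class and let $e\in B_0$. Projecting the copy of index $ea_j$ to $Y_j$, for each $j\in c$, maps $Z$ onto $Z_c$. Since $N'$ is sufficiently divisible, the pull-back of $S_c$ is invariant. By Lemma \ref{lem:frame}, it equals $(C_{ea_j})_{j\in c}\cdot S_c(1)$. Differentiating along $\eta$, at the diagonal point defined by $y\in H$, gives
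\begin{equation}\label{eq:partial}
dS_c\big((\partial_{\kappa^{1/(ea_j)}})_{j\in c}\big)=\big(D_{\kappa^{1/(ea_j)}}(y)\big)_{j\in c}\cdot S_c(y).
\end{equation}
This is an identity between tangent vectors to the Grassmannian at $S_c(y)$.

\subsubsection*{Step 3: summation}
Add the identities \eqref{eq:partial} over all $\kappa$ and all corresponding $e\in B_0$. For fixed $j$, each $\lambda\in\Sigma$ occurs exactly once as $\kappa^{1/(ea_j)}$. Hence, with $D=\sum_{\lambda\in\Sigma}D_\lambda$,
\[
\partial S_c(y)=D(y)\cdot S_c(y).
\]
Here the same element $D(y)$ acts on every factor of every class.

Let $g(t)\in G(\C)$ solve $g'(t)=D(\exp t\partial)g(t)$, with $g(0)=1$. By uniqueness for differential equations, $S_c(\exp t\partial)=g(t)\cdot S_c(1)$ for all $c$ and all small $t$. By \eqref{eq:equiv}, $\dim V(\exp t\partial)=\dim V(1)$. These points are Zariski dense in $H$, so $\dim V(1)$ is the generic dimension.\qed

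\subsection{The functions along the coset}

\begin{lem}\label{lem:member}
We have $\f(\ba y)\in V(y)$ for all $y\in H(\C)$ near $1$.
\end{lem}

\begin{proof}
Let $\zeta\in H$ be near $1$ and of large prime order $p$. We first show that $q(\sigma^k\zeta)\neq0$ for all $k$. Write $q=\sum q_\mu x^\mu$, and let $K$ be a number field containing $\Gamma$ and the $q_\mu$. Since $\sigma^k\zeta=y_k\cdot T^k\zeta$, the number $q(\sigma^k\zeta)$ is the value at a primitive $p$-th root of unity of a polynomial
\[
\sum_\mu q_\mu x^\mu(y_k)X^{r_\mu}\in K[X],\qquad0\leq r_\mu<p.
\]
This polynomial is non-zero, because its value at $1$ is $q(y_k)$. It has fewer than $p$ terms. So it is not divisible by the $p$-th cyclotomic polynomial, which is irreducible over $K$ for large $p$. Thus $q(\sigma^k\zeta)\neq0$.

As $p$ is prime to the degree of $T$ on $Y$, we have $T^e\zeta=\zeta$ for some $e\geq1$. Translation by $\zeta$ commutes with $\sigma^e$, and multiplies each monomial by a root of unity. It therefore preserves the rings $\cO_j$, the valuations and purity. It turns \eqref{eq:factor} into a factorization of $\f(\ba\zeta y)$ for $\sigma^e$. The new matrices are defined and invertible along the orbit, by the first paragraph, and the new envelopes are the translates of the $S_c$. By \eqref{eq:value} and Lemma \ref{lem:values}, $\f(\ba\zeta)\in V(\zeta)$.

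These points $\zeta$ are dense near $1$ in the maximal compact subgroup of $H(\C)$, which is a set of uniqueness for holomorphic functions. Since $V$ is a holomorphic subbundle by Proposition \ref{prop:rank}, the lemma follows.
\end{proof}

\section{Proofs of the main results}\label{sec:final}

When we use Lemma \ref{lem:normal}, the given matrix and point are called $T_0$ and $\ba_0$. Iterating the system gives a $T$-Mahler system for which $\ba$ is regular. It also gives
\begin{equation}\label{eq:shift}
\f(T^b\z)=J(\z)\f(\z),
\end{equation}
where $J$ is a rational matrix, defined and invertible at $\ba_0$. Kronecker powers of $\f$ and of $(1,\f)$ satisfy Mahler systems for which $\ba_0$ is still regular.

\subsection{Proof of Theorem \ref{thm:lift}}

Replacing $\f$ by a Kronecker power, we may assume that $P$ is a linear form $\tau$. If $\f$ vanishes on $\ba Y\supset T^b\V(T_0,\ba_0)$, then $Q=P$ works. Otherwise Section \ref{sec:reduction} applies.

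The form $\tau'=\tau J(\ba_0)^{-1}$ vanishes at $\f(\ba)$, hence on $V(1)$ by \eqref{eq:smallest}. By Proposition \ref{prop:rank}, it extends to a row vector $\tau'(y)$ of rational functions on $H$, defined at $1$, that vanishes on $V(y)$. By Lemma \ref{lem:member}, $\tau'(y)\f(\ba y)=0$ near $1$. Put
\[
\tau(\z)=\tau'(T^b\z/\ba)\,J(\z),\qquad\z\in\ba_0H_0=\V(T_0,\ba_0).
\]
Then $\tau(\ba_0)=\tau$, and $\tau(\z)\f(\z)=0$ near $\ba_0$ by \eqref{eq:shift}. Write the entries of $\tau(\z)$ as quotients of elements of $\Q[\z]$, with a common denominator equal to $1$ at $\ba_0$. The numerators are the coefficients of the required $Q$.\qed

\begin{proof}[Proof of Corollary \ref{cor:trdeg}]
Consider the monomials of degree at most $\delta$ in $f_1,\ldots,f_m$. Lifting a basis of the linear relations between their values shows that their rank over $\Q(\V)$ is at most the rank of their values over $\Q$. Conversely, suppose that some of them satisfy a non-trivial linear relation with coefficients in $\Q[\V]$. The Taylor terms of lowest order of these coefficients at $\ba$ give a non-trivial relation between the values. So the two ranks agree for every $\delta$. Their order of growth in $\delta$ gives the two transcendence degrees.
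\end{proof}

\subsection{Proof of Proposition \ref{prop:coset}}

For (i), let $(\mu_a)$ be a resonance, and put $\mu(k)=\sum_a\mu_aT^{ak}$. Then $\ba^{\mu(k)}$ equals a constant $\gamma$ for all positive multiples $k$ of some $k_0$. Let $\chi$ be the characteristic polynomial of $\bigoplus_aT^{ak_0}$, the sum being over the support of the resonance. The Cayley--Hamilton theorem gives $\gamma^{\chi(1)}=1$, and $\chi(1)\neq0$. Thus $\gamma$ is a root of unity. So $\mu(k)$ is trivial on the identity component of the closure of $\ba^\Z$.

For (ii), use the notation of Lemma \ref{lem:normal}. By Corollary \ref{cor:dense}, the closure in question is $\ba Y$. A resonance is a single character, and it is trivial on $Y$ by \eqref{eq:SML}. Since $TY=Y$, we get $Y\subset H_0$. On the other hand, $T^bH_0\subset Y$ for all $b\geq1$. Hence $T^bH_0=Y$.

For (iii), Condition (b) implies that all variables have the same type, so $\A=\{1\}$. If $\mu$ is a resonance, then the constant $(T^k\ba)^\mu$ is a root of unity, as in (i). Condition (c), applied to a multiple of $\mu$, gives $\mu=0$.\qed

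\subsection{Proof of Theorem \ref{thm:purity}}

Replace each $\f_i$ by $(1,\f_i)^{\otimes\delta}$, with $\delta$ arbitrary. It suffices to show that the rank over $\Q$ of the coordinates of $\bigotimes_i\f_i(\ba_i)$ is the product of the ranks for the $\f_i(\ba_i)$. By \eqref{eq:shift}, these ranks do not change under normalization.

Normalize $\bigoplus T_i$, which normalizes all the systems with the same groups $\Gamma$ and $\Omega$. Apply Section \ref{sec:reduction} to each system. By the hypothesis on the growth rates, the orbits $Z_c$ of all the systems together form a separated family. By Theorem \ref{thm:families} and \eqref{eq:value}, the smallest subspace defined over $\Q$ containing $\bigotimes_i\f_i(\ba_i)$ is $\bigotimes_iV_i(1)$. Its dimension is the rank in question, and we conclude by \eqref{eq:smallest}.\qed

\subsection{Proof of Theorem \ref{thm:liouville}}

Apply Section \ref{sec:reduction} to $(1,\f)^{\otimes\delta}$, and put $\xi=\bigotimes_c\Psi_c[0]$. By \eqref{eq:shift} and \eqref{eq:value}, $P(\f(\ba_0))=\tau(\xi)$ for a linear form $\tau$ over a fixed number field, with $h(\tau)\leq h(P)+O(1)$. If this number is non-zero, then $\tau$ does not vanish on $\bigotimes S_c(1)$, by Lemma \ref{lem:values}. Theorem \ref{thm:families} gives the inequality.

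Finally, let $\gamma=P_1(\f(\ba_0))/P_2(\f(\ba_0))$ be transcendental, with $P_1,P_2\in\Q[\X]$. For non-zero $R\in\Z[X]$ of degree at most $e$, apply the inequality to $P_2^eR(P_1/P_2)$. This gives $|R(\gamma)|\geq\exp(-C_e(1+h(R)))$. So $\gamma$ is not a $U$-number.\qed

\end{document}
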